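\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\hh}{\mathbf h}
\newcommand{\ee}{\mathbf e}

\begin{document}
\title[Dimension of linearly contractible manifolds]{Assouad-Nagata dimension of linearly contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A metric space is linearly contractible if every ball can be contracted inside the concentric ball of $C$ times the radius. We show that this condition does not bound the Assouad-Nagata dimension of a geodesic $n$-manifold for any $n\ge 3$. Every closed smooth $n$-manifold has a geodesic, linearly locally contractible metric of finite volume and infinite Assouad-Nagata dimension. On $\RR^n$ there is a linearly contractible Riemannian metric of bounded geometry that contains an expander with bounded distortion. As a corollary, the coarse assembly map of a linearly contractible $3$-manifold of bounded geometry need not be surjective.
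\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

Gromov's asymptotic dimension~\cite{Gro} and the Assouad-Nagata dimension~\cite{Ass,LS} are metric versions of covering dimension. Their finiteness has strong consequences. A proper space of finite asymptotic dimension satisfies the coarse Baum-Connes conjecture~\cite{Yu}. A space of finite Assouad-Nagata dimension has good Lipschitz extension properties and embeds quasisymmetrically into a finite product of trees~\cite{LS}.

For surfaces these dimensions are controlled by topology alone. Fujiwara and Papasoglu~\cite{FP} proved that every geodesic metric on the plane has finite Assouad-Nagata dimension, and the sharp bound $2$ was found in~\cite{JL,BBEGLPS}. Nothing of the kind holds for $\RR^3$, since any graph can be drawn there and then made short~\cite[Proposition 5.3]{FP}. Some quantitative form of contractibility has to be assumed.

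Convexity is enough in dimension three. J{\o}rgensen and Lang~\cite{JL} showed that Hadamard $3$-manifolds have Assouad-Nagata dimension $3$. Papasoglu and Swenson~\cite{PS} recently extended this bound to proper metric $3$-manifolds with a convex geodesic bicombing. Uniform contractibility is not enough in higher dimensions. Dranishnikov, Ferry and Weinberger~\cite{DFW} used a dimension-raising cell-like map to build an exotic uniformly contractible metric on $\RR^8$, without bounded geometry. The work of Sapir~\cite{Sap} and Osajda~\cite{Osa} gives closed aspherical manifolds of dimension $4$ and higher whose universal covers coarsely contain expanders.

This leaves the scale invariant condition between the two, linear contractibility. Its local form is a standard hypothesis in analysis on metric manifolds~\cite{Sem,BMW}. We ask whether it makes the Assouad-Nagata dimension of a geodesic manifold finite, at least in dimension three, or at least in the presence of bounded geometry. The purpose of this paper is to show that it does not, even when both restrictions are imposed.

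\subsection{Dimension}

A family of subsets of a metric space is {\it $s$-separated} if distinct members are at distance at least $s$. It is {\it $D$-bounded} if all members have diameter at most $D$.

\begin{Def}
A metric space has {\it asymptotic dimension} at most $k$ if for every $s>0$ there is $D$ such that the space is covered by $k+1$ families, each $s$-separated and $D$-bounded. It has {\it Assouad-Nagata dimension} at most $k$ if one can take $D=cs$ for all $s>0$, with $c$ independent of $s$.
\end{Def}

An {\it expander} is a sequence of finite connected cubic graphs $\Gamma_i$, with vertex sets $V_i$ and $|V_i|\to\infty$, for which there is a constant $P$ such that
\begin{equation}\label{poincare}
\frac1{|V_i|}\sum_{u,z\in V_i}\|f(u)-f(z)\|^2\le P\sum_{u\in V_i}\sum_{v\sim u}\|f(u)-f(v)\|^2
\end{equation}
for all maps $f$ from $V_i$ to a Hilbert space. We give $V_i$ the graph metric $d_{\Gamma_i}$.

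By Morgenstern~\cite{Mor} there is an expander whose girths $g_i$ are bounded below by a positive multiple of $\log|V_i|$. We fix one and discard the graphs with $g_i<100$. The diameters in an expander are $O(\log|V_i|)$, so there is a constant $A\ge 280$ with
\begin{equation}\label{girth}
\log|V_i|\le Ag_i\qquad\text{and}\qquad \diam\Gamma_i\le Ag_i .
\end{equation}

\begin{Def}
A space $(X,d)$ {\it contains the expander at the scales $a_i>0$} if the sets $V_i$ can be placed in $X$ so that
$$A^{-1}a_i\,d_{\Gamma_i}(u,v)\le d(u,v)\le Aa_i\,d_{\Gamma_i}(u,v)\qquad\text{for all } i \text{ and all } u,v\in V_i .$$
\end{Def}

\subsection{Linearly contractible manifolds}

We write $B(p,s)$ for the open ball of radius $s$ about $p$.

\begin{Def}
A metric space is {\it linearly contractible} if there is $C$ such that the inclusion $B(p,s)\to B(p,Cs)$ is null-homotopic for all $p$ and all $s>0$. A compact space is {\it linearly locally contractible} if this holds for all $p$ and all $s$ below some $s_0>0$.
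\end{Def}

A complete Riemannian manifold has {\it bounded geometry} if its sectional curvature is bounded and its injectivity radius is positive. We can now state our main theorem.

\begin{Thm}\label{main}
Let $n\ge3$.
\begin{itemize}
\item[(a)] Every closed connected smooth $n$-manifold has a geodesic, linearly locally contractible metric $d$ which induces its topology and contains the expander at some scales $a_i\to0$. This metric has finite Hausdorff $n$-measure and infinite Assouad-Nagata dimension.
\item[(b)] There is a complete, linearly contractible Riemannian metric of bounded geometry on $\RR^n$ which contains the expander at the scales $a_i=1$. This metric has infinite asymptotic dimension.
\end{itemize}
Moreover, in {\rm(a)} there is a Riemannian distance $d_0$ with the following property. For every nondecreasing $\omega\colon(0,\infty)\to(0,\frac12]$ with $\lim_{t\to0}\omega(t)=0$, one can choose $d$ so that $\omega(d_0)\,d_0\le d\le d_0$.
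\end{Thm}

The restriction $n\ge3$ is necessary, because geodesic planes and geodesic $2$-spheres have Assouad-Nagata dimension at most $2$ \cite{JL,PS}. The function $\omega$ cannot be replaced by a positive constant, because the dimension is a bi-Lipschitz invariant.

\begin{Cor}\label{cor}
The spaces in {\rm(a)} have no quasisymmetric embedding into a Hilbert space, and those in {\rm(b)} have no coarse embedding into one. Let $M$ be the manifold constructed for {\rm(b)} with $n=3$, and let $C^*M$ be its Roe algebra. Then $K_0(C^*M)$ has an element of infinite order. In particular the coarse assembly map $0=K_0(M)\to K_0(C^*M)$ is not surjective.
\end{Cor}

The last statement rests on the use of expanders against the coarse Baum-Connes conjecture, which is due to Higson; see~\cite{HLS,WY}. We make no claim about manifolds with a cocompact group of isometries. Our contractions are controlled in diameter only, and we do not know whether Lipschitz control would force finite dimension for $n=3$.

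\subsection{Idea of the proof of the main theorem}

Take one cubic graph $\Gamma$ of girth $g$ and draw it in $\RR^n$ with long straight wires, in the manner of Kolmogorov and Barzdin~\cite{KB}. We want to change the metric so that each wire has bounded length. Imposing distances by shortening an embedded graph is an old device; see~\cite{FO,FP}. Three things have to be arranged.

First, balls near a wire must stay contractible. So we shrink only the direction of the wire, by a factor that is monotone in the distance from it. Every ball of such a metric lies in a convex set of comparable diameter, no matter how small the factor is.

Second, the curvature must stay bounded. This limits the shrinking to an exponential rate, so it takes a tube of radius about $\log|V(\Gamma)|$. By~(\ref{girth}) we can afford that. Such tubes would overlap at the vertices, so we taper their ends. We call the resulting bodies spindles. A ball of radius much smaller than $g$ that meets several spindles lies in a thin neighborhood of a subtree of the drawing.

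Third, a ball of radius comparable to $g$ contains cycles of $\Gamma$, and these are very large curves in $\RR^n$. We do not construct discs for them. Instead we fill a cube around the drawing with more spindles, at distance comparable to $g$ from each other and from the wires. The whole cube then has diameter $O(g)$, and it is convex. The new spindles change no distance in $\Gamma$ below the scale $g$, and by~(\ref{girth}) the graph has no distances much above that scale.

\section{Spindles}\label{section spindles}

This section contains the estimates for one or two spindles. The symbols $|\cdot|$ and $\dist$ always refer to the Euclidean metric, whose tensor is denoted by $\ee$. Fix numbers $g\ge100$ and $\lambda\ge1$. Fix also a smooth function $\psi\colon\RR\to\RR$ that vanishes on $(-\infty,0]$ and satisfies $0\le\psi'\le1$, $|\psi''|\le2$, and $\psi'=1$ on $[1,\infty)$. Then $\psi(u)\ge\max\{0,u-1\}$.

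Let $\sigma\subset\RR^n$ be a segment of length $L\ge100g$. Choose Euclidean coordinates $(x,w)\in\RR\times\RR^{n-1}$ in which $\sigma=[0,L]\times\{0\}$, and put
$$r(x)=\min\Big\{g,\ \frac{x-10}2,\ \frac{L-x-10}2\Big\}.$$
Choose a smooth function $\rho$ on $\RR$ with $r-1\le\rho\le r$.

\begin{Def}
The {\it spindle} of $\sigma$ is the set $K_\sigma=\{(x,w): |w|\le r(x)\}$. The {\it spindle metric} on $\RR^n$ is
$$\hh_\sigma=F(x,w)^2dx^2+|dw|^2,\qquad F(x,w)=\exp\Big(-\lambda\,\psi\big(\rho(x)-\sqrt{1+|w|^2}\,\big)\Big).$$
\end{Def}

The spindle is compact and lies within distance $g$ of $\sigma$. It is at distance $10$ from each end of $\sigma$. The function $F$ is smooth, takes values in $(0,1]$, and is a nondecreasing function of $|w|$ for each $x$. It equals $1$ near every point that is not interior to $K_\sigma$. Thus $\hh_\sigma\le\ee$, with equality near all such points.

\begin{Lem}\label{short core}
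If $L\le e^{\lambda(g-3)}$, then the $\hh_\sigma$-length of $\sigma$ is at most $40$.
\end{Lem}

\begin{proof}
We have $F(x,0)\le\exp(-\lambda\max\{0,r(x)-3\})$. The part of $\sigma$ where $r=g$ has length at most $Le^{-\lambda(g-3)}\le1$. Each of the two remaining parts has length at most
$$\int_0^\infty\exp\big(-\max\{0,(t-16)/2\}\big)\,dt=18 .\qedhere$$
\end{proof}

\begin{Def}
A ball $B(p,s)$ is {\it $C$-good} if there is a contractible set $U$ with $B(p,s)\subset U\subset B(p,Cs)$.
\end{Def}

\begin{Lem}\label{one spindle}
Every ball of $\hh_\sigma$ is $4$-good.
\end{Lem}

\begin{proof}
Let $p=(x_0,w_0)$. Let $\Delta\subset\RR^{n-1}$ be the open Euclidean ball of radius $s$ about $w_0$, and let $w_1$ be the point of its closure nearest to $0$. By monotonicity, $F(x,w_1)\le F(x,w)$ for all $x$ and all $w\in\Delta$. Consider the interval and the convex set
$$I=\Big\{x: \Big|\int_{x_0}^xF(t,w_1)\,dt\Big|<s\Big\},\qquad U=I\times\Delta .$$
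A path of length less than $s$ starting at $p$ stays in $\RR\times\Delta$. Its projection to $\RR\times\{w_1\}$ is not longer, so the path stays in $U$. Hence $B(p,s)\subset U$.

Conversely, join $(x,w)\in U$ to $p$ by straight segments through $(x,w_1)$ and $(x_0,w_1)$. The total length is less than $2s+s+s$.
\end{proof}

\begin{Lem}\label{curvature}
The sectional curvature of $\hh_\sigma$ is at most $\lambda^2+3\lambda$ in absolute value. The volume of every unit ball is bounded below by a positive constant that depends only on $n$ and $\lambda$.
\end{Lem}

\begin{proof}
Use the orthonormal coframe $\theta^0=F\,dx$, $\theta^a=dw^a$ for $1\le a<n$. The connection forms are $\theta^0_a=-\theta^a_0=(\partial_aF)\,dx$ and $\theta^a_b=0$. The curvature forms are therefore
$$\Omega^0_a=\sum_b\frac{\partial_a\partial_bF}{F}\,\theta^b\wedge\theta^0,\qquad\Omega^a_b=0 .$$
So every sectional curvature is bounded in absolute value by $\|\Hess_wF\|/F$. The gradient and the Hessian of $\sqrt{1+|w|^2}$ have norm at most $1$. It follows that $|\nabla_w\log F|\le\lambda$ and $\|\Hess_w\log F\|\le3\lambda$, which gives the first claim.

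The unit ball about $(x_0,w_0)$ contains all $(x,w)$ with $|w-w_0|<\frac12$ and $|\int_{x_0}^xF(t,w_0)\,dt|<\frac12$. On this set $F(x,w)\ge e^{-\lambda/2}F(x,w_0)$. Its volume is thus at least $e^{-\lambda/2}$ times the volume of a Euclidean $(n-1)$-ball of radius $\frac12$.
\end{proof}

\begin{Lem}\label{two spindles}
Suppose that segments $\sigma$ and $\tau$ have a common end $v$ and form an angle of at least $\pi/2$ there. Then for all $p\in K_\sigma$ and $q\in K_\tau$,
$$|p-q|\ge\tfrac12|p-v|\ge5\qquad\text{and}\qquad\dist(p,\tau)\ge\dist(p,\sigma).$$
\end{Lem}

\begin{proof}
Each spindle lies in the cone about its segment with apex $v$ and half-angle $\arctan\frac12<\pi/6$. So the angle between $p-v$ and $q-v$ is at least $\pi/6$, and the first claim follows. For the second, take $v$ as the origin and write $p=(x,w)$. Since $\tau\subset\{x\le0\}$, we get $\dist(p,\tau)\ge x\ge|w|=\dist(p,\sigma)$.
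\end{proof}

The next observation lets us ignore changes of the metric that a ball does not meet.

\begin{Lem}\label{locality}
Let $\hh\le\hh'$ be metric tensors that agree on the $\hh$-ball $B(p,s)$. Then this ball equals the $\hh'$-ball with the same center and radius. If it is $C$-good for $\hh'$, then it is $C$-good for $\hh$.
\end{Lem}

\begin{proof}
Every $\hh'$-ball is contained in the $\hh$-ball with the same center and radius. A path from $p$ of $\hh$-length less than $s$ stays where the tensors agree, so it has the same $\hh'$-length. Both claims follow.
\end{proof}

\section{Proof of the main theorem}\label{section proof}

We begin with a single connected cubic graph $\Gamma$ that has $N$ vertices and girth $g\ge100$.

Draw $\Gamma$ in $\RR^3\times\{0\}\subset\RR^n$ as follows. Put the $k$-th vertex at $(4k,0,0)$, and assign the numbers $4k-1$, $4k$, $4k+1$ to the three edge ends at that vertex. Join the vertex to the points $(4k\pm1,0,0)$ by unit segments. Number the edges from $1$ to $3N/2$. If the ends of the $j$-th edge received the numbers $a$ and $b$, draw the five segments of the path
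$$(a,0,0),\ (a,j,0),\ (a,j,1),\ (b,j,1),\ (b,j,0),\ (b,0,0).$$
Call all these segments {\it wires}. Each number $a$ belongs to one edge end and each $j$ to one edge, so the drawing has no crossings. The wires are the edges of a subdivision $\Lambda\subset[0,5N]^n$ of $\Gamma$, in which each edge of $\Gamma$ is cut into at most $7$ parts. Two distinct wires either have a common end, where they form an angle $\pi/2$ or $\pi$, or are at distance at least $1$. We write $d_\Lambda$ for the combinatorial distance between vertices of $\Lambda$.

For $1\le j\le n$, a {\it rail} of direction $j$ is a segment of length $5N$ in $[0,5N]^n$, parallel to the $j$-th axis, whose other coordinates all lie in $\ZZ+\frac j{n+1}$. We use all rails. Since $n\ge3$, two rails of different directions have a coordinate that is constant on both, so their distance is at least $\frac1{n+1}$. A point of $\Lambda$ has at most one non-integer coordinate, so the distance from a rail to $\Lambda$ is at least $\frac1{n+1}$ too.

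Now dilate the whole picture by $m=25(n+1)g\ge100g$, keeping the same names. Disjoint wires are then at distance at least $100g$. A rail is at distance at least $25g$ from every wire and every other rail. Form the spindles of all wires and rails, with
\begin{equation}\label{lambda}
\lambda=1+\frac{\log(5Nm)}{g-3}.
\end{equation}
They lie in the interior of the cube $Q=[-m,(5N+1)m]^n$. By~\ref{two spindles}, any two of them are at distance at least $5$. The distance is at least $23g$ unless they belong to wires with a common end.

Let $\hh_\Gamma$ be the smooth metric that equals $\hh_\sigma$ on each spindle $K_\sigma$ and $\ee$ elsewhere. Then $\hh_\Gamma\le\hh_\sigma\le\ee$ for every $\sigma$. By~\ref{short core}, every wire and every rail has length at most $40$. Through Proposition~\ref{block}, $d$ denotes the distance of $\hh_\Gamma$.

\begin{Lem}\label{height}
The function $\eta(p)=\min\{\dist(p,\Lambda),20g\}$ is $1$-Lipschitz for $d$.
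\end{Lem}

\begin{proof}
On the spindle of a wire, $\eta=|w|$ by~\ref{two spindles}. On the spindle of a rail, $\eta=20g$. Near a point that is interior to no spindle, the metric is Euclidean. So every point has a neighborhood in which the variation of $\eta$ along a path is at most the length of the path.
\end{proof}

\begin{Lem}\label{chain}
Let $\sigma$ and $\tau$ be wires, with ends $u$ and $v$ respectively. If $\dist(p,\sigma)\le10g$, $\dist(q,\tau)\le10g$ and $d(p,q)<10g$, then
$$d_\Lambda(u,v)\le\tfrac15\,d(p,q)+3 .$$
\end{Lem}

\begin{proof}
Let $\gamma$ be a shortest path from $p$ to $q$. By~\ref{height} we have $\eta<20g$ on $\gamma$, so $\gamma$ misses the spindles of the rails. Let $K_{\sigma_1}$ be the first spindle that $\gamma$ meets. Let $K_{\sigma_{j+1}}$ be the first one it meets after leaving $K_{\sigma_j}$ for the last time. This gives distinct wires $\sigma_1,\dots,\sigma_k$, possibly with $k=0$. Put $\sigma_0=\sigma$ and $\sigma_{k+1}=\tau$.

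The metric is Euclidean along the $k+1$ stretches of $\gamma$ that lead from $p$ to the first of these spindles, from each to the next, and from the last to $q$. Hence $\dist(\sigma_j,\sigma_{j+1})<30g$ for $0\le j\le k$, and so $\sigma_j$ meets $\sigma_{j+1}$. It follows that $d_\Lambda(u,v)\le k+2$. Each stretch between two spindles has length at least $5$, so $5(k-1)\le d(p,q)$.
\end{proof}

The open Euclidean ball of radius $10$ about a vertex of $\Lambda$ meets no spindle. Distinct vertices therefore satisfy $d(u,v)\ge10$, and then $\frac15d(u,v)+3\le\frac12d(u,v)$. By~\ref{chain}, for all vertices of $\Lambda$,
\begin{equation}\label{distance Lambda}
\min\{2d_\Lambda(u,v),10g\}\le d(u,v)\le40\,d_\Lambda(u,v).
\end{equation}
In particular, for all vertices of $\Gamma$,
\begin{equation}\label{distance Gamma}
\min\{d_\Gamma(u,v),g\}\le d(u,v)\le280\,d_\Gamma(u,v).
\end{equation}

\begin{Lem}\label{cube}
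The $d$-diameter of $Q$ is at most $D_ng$, where $D_n=125\,n^{3/2}(n+1)$.
\end{Lem}

\begin{proof}
Suppose that two points of $Q$ differ only in the $j$-th coordinate. Then both are within Euclidean distance $2\sqrt n\,m$ of one rail of direction $j$. So their $d$-distance is at most $4\sqrt n\,m+40\le5\sqrt n\,m$. Now change the $n$ coordinates one at a time.
\end{proof}

\begin{Prop}\label{block}
Every ball of $\hh_\Gamma$ is $C_n$-good, where $C_n=100D_n+3$.
\end{Prop}

\begin{proof}
Let $B=B(p,s)$. If $B$ meets at most one spindle, it is $4$-good by~\ref{one spindle} and~\ref{locality}. Assume that it meets at least two.

Suppose first that $s>g/100$. The metric is Euclidean outside $Q$, so $\dist(\cdot,Q)$ is $1$-Lipschitz for $d$. Since $B$ meets $Q$, it lies in the convex set $U=\{\dist(\cdot,Q)<2s\}$. By~\ref{cube}, every point of $U$ is at distance less than $3s+D_ng\le C_ns$ from $p$.

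Now suppose that $s\le g/100$. For a wire $\sigma$, let $W_\sigma$ be its open Euclidean $6s$-neighborhood. These sets are convex, and two of them meet only if their wires meet.

{\bf Claim 1.} We have $s>2$, and the sets $W_\sigma$ cover $B$.

{\it Proof of Claim 1.} Some path in $B$ of length less than $2s$ joins two different spindles. It contains a stretch, along which the metric is Euclidean, from a point $q$ of one spindle to another spindle. As $2s<23g$, these two spindles belong to wires with a common end $v$. By~\ref{two spindles}, $10\le|q-v|<4s$. Hence $s>2$ and $\eta(q)<4s$. By~\ref{height}, $\eta<6s$ on $B$. The claim follows because $6s<20g$.

Let $T$ be the union of the wires $\sigma$ for which $W_\sigma$ meets $B$, and let $U\supset B$ be the union of these sets $W_\sigma$. Every point of $T$ is at distance less than $s+6s+40<27s$ from $p$. Therefore $U\subset B(p,33s)$.

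{\bf Claim 2.} The set $U$ is contractible.

{\it Proof of Claim 2.} The graph $T$ is connected because $B$ is. Any two of its vertices satisfy $d(u,v)<54s<10g$, and so $d_\Lambda(u,v)<27s\le0.27g$ by~(\ref{distance Lambda}). The girth of $\Lambda$ is at least $g$, so a ball of radius $0.27g$ in $\Lambda$ spans no cycle. Thus $T$ is a tree.

We show by induction that the union of the sets $W_\sigma$ over the wires of any subtree is contractible. Let $\sigma$ be a terminal wire, attached to the rest of the subtree at $v$, and let $U'$ be the union over the other wires. Then $W_\sigma\cap U'$ is a union of convex sets $W_\sigma\cap W_\tau$, all of which contain $v$. So it is star-shaped. If two contractible open subsets of $\RR^n$ have contractible intersection, their union is contractible. This proves the claim, and $B$ is $33$-good.
\end{proof}

Next we put the metrics $\hh_{\Gamma_i}$ together. Let $R_i$ and $a_i$ be positive numbers such that $a_i$ times the Euclidean diameter of the cube of $\Gamma_i$ is less than $R_i$. In particular $R_i\ge100a_ig_i$. A similarity of ratio $a_i$ takes that cube to a cube $Q_i$ in the shell $\{R_i<|p|<2R_i\}$. We use it to carry $a_i^2\hh_{\Gamma_i}$ to a metric $\hh_i\le\ee$, which is Euclidean outside $Q_i$. The two parts of the theorem correspond to two choices of the numbers:
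\begin{itemize}
\item[(a)] $R_1\le1$ and $R_{i+1}\le R_i/10$, with the $a_i$ small enough;
\item[(b)] $a_i=1$ and $R_{i+1}\ge10R_i$, with the $R_i$ large enough.
\end{itemize}
Let $\hh$ equal $\hh_i$ on each $Q_i$ and $\ee$ elsewhere. It is smooth, except at the origin in case (a). From now on $d$ is the infimum of the $\hh$-lengths of piecewise smooth paths.

\begin{Prop}\label{assembly}
In both cases $d$ is a proper geodesic metric that induces the usual topology of $\RR^n$. All its balls are $C_n$-good, and it contains the expander at the scales $a_i$.
\end{Prop}

\begin{proof}
The metric is Euclidean on the shells $\{R_i/5<|p|<R_i\}$ and $\{2R_i<|p|<10R_i\}$. Hence
\begin{equation}\label{gap}
d(Q_i,Q_j)\ge\tfrac45R_i\ge80a_ig_i\qquad\text{for } j\ne i .
\end{equation}
Let $R_i$ be the largest of the radii not exceeding $|p|$. Then $d(0,p)\ge\frac45R_i+\max\{0,|p|-2R_i\}$. If there is no such radius, then $d(0,p)=|p|$. In all cases $\frac25|p|\le d(0,p)\le|p|$. So $d$ is a proper length metric with the usual topology, and it is therefore geodesic.

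A ball that meets at most one cube is $C_n$-good by~\ref{block} and~\ref{locality}. Suppose that $B=B(p,s)$ meets several cubes, and let $Q_i$ be the one with the largest $R_i$. By~(\ref{gap}), $R_i<\frac52s$. Every point of $B$ is joined to $Q_i$ by a path in $B$ of length less than $2s$, and the metric is Euclidean along the part of this path outside $\{|q|\le2R_i\}$. So $B$ lies in the convex set $\{|q|<7s\}$. That set lies in $B(p,14s)$, since $\hh\le\ee$.

By~(\ref{gap}), a path of length less than $a_ig_i$ that starts in $Q_i$ meets no other cube. So~(\ref{distance Gamma}) gives
$$a_i\min\{d_{\Gamma_i}(u,v),g_i\}\le d(u,v)\le280\,a_i\,d_{\Gamma_i}(u,v)\qquad\text{for } u,v\in V_i .$$
The last assertion now follows from~(\ref{girth}).
\end{proof}

The following counting argument is well known.

\begin{Lem}\label{infinite}
A space that contains the expander at some scales $a_i$ has infinite Assouad-Nagata dimension. If all $a_i=1$, it has infinite asymptotic dimension.
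\end{Lem}

\begin{proof}
Suppose that the dimension in question is at most $k$, and fix $j$ with $2^j>k+1$. Restrict to $V_i$ a cover given by the definition for $s=(2j+1)Aa_i$. With respect to $d_{\Gamma_i}$ we get $k+1$ families that are $(2j+1)$-separated and $D$-bounded, with $D$ independent of $i$.

In the cubic tree, a nonempty finite set $E$ of vertices is incident to more than $2|E|$ edges. So its closed $1$-neighborhood has more than $2|E|$ vertices. Once $g_i$ is large compared with $D+j$, it follows that the closed $j$-neighborhood of each member $E$ of our cover has at least $2^j|E|$ vertices. Within one family these neighborhoods are disjoint. Thus the $k+1$ families cover at most $(k+1)2^{-j}|V_i|<|V_i|$ vertices, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For (b), by~\ref{assembly} and~\ref{infinite} it remains only to check bounded geometry. By~(\ref{girth}), the numbers~(\ref{lambda}) are bounded independently of $i$. So the sectional curvature is bounded, by~\ref{curvature}. A unit ball meets at most one spindle, since a path between two spindles has length at least $5$. By~\ref{locality} and~\ref{curvature}, the volumes of unit balls have a positive lower bound. A complete manifold with these two properties has positive injectivity radius~\cite[Section 4]{CGT}.

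For (a), give the manifold a Riemannian metric $\hh_0$, with distance $d_0$, in which some open set is isometric to $\{|p|<10\}\subset\RR^n$. On that set replace $\hh_0$ by the tensor $\hh$ of case (a). The change is confined to $Z=\{|p|\le2\}$. By~\ref{assembly}, the resulting length metric $d\le d_0$ induces the topology of the manifold, and so it is geodesic. It has finite Hausdorff $n$-measure because $d\le d_0$. A path from $Q_i$ that leaves the chart has length at least $8>a_ig_i$. So $d$ contains the expander at the scales $a_i$, as in the proof of~\ref{assembly}, and~\ref{infinite} applies.

Let $s$ be smaller than both $1/(C_n+1)$ and the injectivity radius of $\hh_0$. If $B(p,s)$ misses $Z$, then it is an $\hh_0$-ball by~\ref{locality}, and so it is contractible. Otherwise $B(p,s)$ and $B(p,C_ns)$ lie in $\{|q|<3\}$ and coincide with the corresponding balls of $(\RR^n,\hh)$. Then $B(p,s)$ is $C_n$-good. Thus $d$ is linearly locally contractible.

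Finally, let $\omega$ be given. There are numbers $c_i>0$, independent of $a_i$ and $R_i$, with $\hh_i\ge c_i^2\ee$. Choose the radii so small that $2\omega(8R_i)\le c_i$. Let $t=d_0(p,q)>0$. The cubes with $R_i\le t/8$ lie in the $d_0$-ball of radius $t/4$ about the origin. Outside this ball the new tensor is at least $(2\omega(t))^2\hh_0$. Every path from $p$ to $q$ has $\hh_0$-length at least $t/2$ outside the ball. Hence $d(p,q)\ge\omega(t)\,t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Fix $j$. For large $i$ and every $u\in V_i$, at least half of the vertices $z$ satisfy $d_{\Gamma_i}(u,z)\ge j$. For a coarse embedding $f$ of the space in (b), the right side of~(\ref{poincare}) is $O(|V_i|)$. The left side divided by $|V_i|$ is unbounded, since $j$ is arbitrary. So there is no such embedding, as was first observed by Gromov~\cite{GroRW}.

Suppose that $f$ is a quasisymmetric embedding of a space in (a), with distortion function $\vartheta$. For $v\sim u$ and $z$ as above, $\|f(u)-f(v)\|\le\vartheta(A^2/j)\|f(u)-f(z)\|$. Square this, average over $z$, and sum over $u$ and $v$. Then~(\ref{poincare}) gives $1\le6P\vartheta(A^2/j)^2$, which is false for large $j$.

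For the last statement we use the coarse assembly maps $\mu_X\colon KX_0(X)\to K_0(C^*X)$, which are natural for coarse maps, and three known results.
\begin{itemize}
\item[(i)] If a proper geodesic space $M$ is the union of closed sets $E$ and $E'$, then the Mayer-Vietoris sequence
$$K_0(C^*(E\cap E'))\to K_0(C^*E)\oplus K_0(C^*E')\to K_0(C^*M)$$
is exact~\cite{HRY}.
\item[(ii)] If $X$ is proper and has finite asymptotic dimension, then $\mu_X$ is an isomorphism~\cite{Yu}.
\item[(iii)] Let $Y$ be the coarse disjoint union of an expander whose girths tend to infinity. Let $\xi\in K_0(C^*Y)$ be the class of the projection onto the functions that are constant on each graph. Then $k\xi$ is not in the image of $\mu_Y$ for any $k\ge1$. Indeed, $k\xi$ is the class of a non-compact ghost projection, and no such class is in the image~\cite[Section 6]{WY}.
\end{itemize}

Let $\Lambda_i\subset Q_i$ be the drawing of $\Gamma_i$ in $M$. By~\ref{assembly} and~(\ref{gap}), the set $Y=\bigcup V_i$ is a coarse disjoint union as in (iii). Put $E_i=\{\dist(\cdot,\Lambda_i)\le10g_i\}\subset Q_i$ and $E=\bigcup E_i$. Let $E'$ be the closure of $M\setminus E$.

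For $p\in E_i$ choose a wire within Euclidean distance $10g_i$ of $p$. Let $\pi(p)$ be an end of the edge of $\Gamma_i$ that contains this wire, with $\pi(p)=p$ for $p\in V_i$. If $p,q\in E_i$ and $d(p,q)<10g_i$, then~\ref{chain} and~(\ref{gap}) give $d_{\Gamma_i}(\pi(p),\pi(q))\le\frac15d(p,q)+17$. The sets $E_i$ are bounded, $g_i\to\infty$, and different $E_i$ are separated as in~(\ref{gap}). So $\pi\colon E\to Y$ is a coarse map, and it is the identity on $Y$.

A point of $E_i\cap E'$ is at Euclidean distance at least $9g_i$ from every spindle. Distances from it are therefore Euclidean up to the scale $9g_i$. Hence $E\cap E'$ is coarsely equivalent to a subset of Euclidean space, and it has finite asymptotic dimension.

Let $\xi_E$ be the image of $\xi$ in $K_0(C^*E)$, and suppose that $k\xi_E$ vanishes in $K_0(C^*M)$ for some $k\ge1$. By (i) and (ii), $k\xi_E$ comes from $KX_0(E\cap E')$, and so it lies in the image of $\mu_E$. Then $k\xi=\pi_*(k\xi_E)$ lies in the image of $\mu_Y$, contrary to (iii). Thus the image of $\xi$ in $K_0(C^*M)$ has infinite order. The locally finite $K$-homology group $K_0(M)$ is zero because $M$ is homeomorphic to $\RR^3$.
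\end{proof}

\end{document}
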